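# A short proof that logarithmic cylinder cascades are ergodic, for every irrational rotation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fayad and Lemańczyk proved that, for almost every $\alpha$, the map $(x,y)\mapsto(x+\alpha,\,y+\varphi(x))$ is ergodic whenever $\varphi$ has zero mean and a logarithmic singularity. We give a short elementary proof. It uses no continued fractions, no Denjoy–Koksma inequality and no Borel–Cantelli lemma. It treats symmetric and asymmetric singularities together, and it works for every irrational $\alpha$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, with Lebesgue measure $\mu$. As in [FaL, Definition 1], a function $\varphi$ has a *logarithmic singularity* at $x_0$ if it is $C^2$ on $\mathbb T\setminus\{x_0\}$ and the limits
$$
A=\lim_{x\to x_0^-}(x-x_0)^2\varphi''(x),\qquad B=\lim_{x\to x_0^+}(x-x_0)^2\varphi''(x)
$$
exist in $\mathbb R\setminus\{0\}$.

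**Theorem 1.** *Let $\alpha$ be any irrational number. Let $\varphi$ have a logarithmic singularity and zero mean. Then*
$$
S(x,y)=(x+\alpha,\;y+\varphi(x))
$$
*is ergodic for Lebesgue measure on $\mathbb T\times\mathbb R$.*

### Previous results

The main theorem of Fayad and Lemańczyk [FaL, Theorem 1] is this statement for almost every $\alpha$. They quote the symmetric case from Frączek and Lemańczyk [FrL], who proved it for all irrational $\alpha$. Their proof of the asymmetric case has five steps.

1. Denjoy–Koksma estimates for a model function locate sets, of measure of order $1/\log q_n$, on which the Birkhoff sum at a denominator $q_n$ of $\alpha$ is near a prescribed value.
2. A count of "good and bad holes" shows that these sets are almost independent.
3. A conditional Borel–Cantelli lemma and a density argument give essential values.
4. The metric theory of continued fractions verifies the required arithmetic conditions for almost every $\alpha$.
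5. The estimates are transferred from the model to a general $\varphi$.

I know of no simpler proof in the literature. Berk, Frączek and Trujillo [BFT] extended the Borel–Cantelli method to antisymmetric cocycles over almost every symmetric interval exchange. Symmetric logarithmic singularities over typical interval exchanges are treated in [FU] and [BTU].

### What is new

Section 2 replaces these five steps, and the appeal to [FrL], by a pigeonhole lemma, a calculus lemma and a density argument. It also removes the restriction on $\alpha$, which answers the question raised after Theorem 1 in [FaL]. Section 3, which is not needed for Theorem 1, applies the same proof to integrable power singularities and to interval exchanges.

The idea is to avoid locating the times at which a Birkhoff sum is small. Recurrence supplies *some* point $x$ and *some* large time $n$ at which the sum is nearly $0$. We then slide $x$ to the right until the sum has changed by $\pm a$. The new ingredient, Lemma 2, says that this happens with bounded distortion for **every** $x$ and **every** large $n$. Hence we need no information about the pair $(x,n)$, and no arithmetic.

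Lemma 1 is a form of Atkinson's recurrence theorem [At], and we include its proof. Chevallier and Conze [CC] combined recurrence times with Lebesgue's density theorem for discontinuous cocycles over badly approximable toral rotations. Related arguments for step cocycles appear in [CR] and [ABT]. Stopping when a drift first reaches a prescribed size is familiar from Ratner's work [Ra].

### Notation and tools

Write $Tx=x+\alpha$. For $n\ge0$ put
$$
\varphi_n=\sum_{j=0}^{n-1}\varphi\circ T^j,\qquad \varphi_{-n}=-\varphi_n\circ T^{-n}.
$$
A superscript $(k)$ always denotes the $k$-th derivative.

A real number $a$ is an *essential value* of $\varphi$ if, for every $\varepsilon>0$ and every set $C$ with $\mu(C)>0$, there is $n\in\mathbb Z$ with
$$
\mu\{z\in C:\ T^nz\in C,\ |\varphi_n(z)-a|<\varepsilon\}>0 .
$$
Like [FaL], we use the following textbook fact. It holds for any measurable $\varphi$ over any ergodic automorphism $T$ of a standard probability space.

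**Schmidt's criterion** ([Sch]; [Aa, §8.2]). *The essential values form a closed subgroup of $\mathbb R$. The skew product is ergodic if and only if this subgroup is $\mathbb R$.*

The only other theorems we use are Birkhoff's ergodic theorem, Lebesgue's density theorem, and Weyl's theorem that Birkhoff averages of a continuous function over an irrational rotation converge uniformly to its integral.

## 2. Proof of Theorem 1

Let $d(x)$ be the distance from $x$ to $x_0$ in $\mathbb T$. The left and right limits of $d^2\varphi''$ at $x_0$ are $A$ and $B$. By l'Hôpital's rule, those of $d\,\varphi'$ are $A$ and $-B$. In particular $\varphi=O(|\log d|)$, so $\varphi$ is integrable.

Put $k=2$ if $AB>0$, and $k=1$ if $AB<0$. Then the two limits of $d^k\varphi^{(k)}$ have the same sign. We may assume they are positive, since replacing $\varphi$ by $-\varphi$ conjugates $S$ by $y\mapsto -y$. So there are constants $c,K>0$ with
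$$
|\varphi''|\le K d^{-2},\qquad \varphi^{(k)}\ge 2c\,d^{-k}-K\qquad\text{on }\mathbb T\setminus\{x_0\}. \tag{1}
$$

**Lemma 1 (recurrence).** *Let $\mu(D)>0$, $\varepsilon>0$ and $N\ge1$. There are $x\in D$ and $n\ge N$ such that $T^nx\in D$ and $|\varphi_n(x)|<\varepsilon$.*

*Proof.* By Birkhoff's theorem there is a point $u$, outside the orbit of $x_0$, such that $\varphi_m(u)=o(m)$ and the set $J=\{m\ge0: T^mu\in D\}$ has positive density. The numbers $\varphi_m(u)$, $0\le m\le M$, are covered by $o(M)$ intervals of length $\varepsilon/2$. So for large $M$, one of these intervals contains $\varphi_m(u)$ for more than $N$ indices $m\in J$. Choose two of these indices $i,j$ with $j-i\ge N$. Take $x=T^iu$ and $n=j-i$. Then $|\varphi_n(x)|=|\varphi_j(u)-\varphi_i(u)|<\varepsilon$. ∎

**Lemma 2 (sliding).** *There is $n_0$ with the following property. Let $0<a<c/200$, let $n\ge n_0$, and let $x$ be any point at which $\varphi_n$ is defined. Then there is $r\in(0,n^{-1/2}]$ such that*
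$$
\Big|\,|\varphi_n(x+h)-\varphi_n(x)|-a\,\Big|\le (a+K)\Big(1-\frac hr\Big)\qquad\text{for }0\le h\le r. \tag{2}
$$

*Proof.* **The scale.** Define
$$
\rho_n(x)=\Big(\sum_{j=0}^{n-1}d(T^jx)^{-2}\Big)^{-1/2}.
$$
Since $\int d^{-k}\,d\mu=\infty$, there is a continuous function $\psi\le d^{-k}$ with $\int\psi\,d\mu>K/c$. Weyl's theorem, applied to $\psi$, gives $n_0$ such that
$$
c\sum_{j=0}^{n-1}d(T^jx)^{-k}\ge Kn\qquad\text{for all }x\text{ and all }n\ge n_0. \tag{3}
$$
Sum (1) along the orbit and use (3). Wherever $\varphi_n$ is defined, we get
$$
|\varphi_n''|\le K\rho_n^{-2},\qquad \varphi_n^{(k)}\ge c\sum_{j=0}^{n-1}(d\circ T^j)^{-k}\ge c\,\rho_n^{-k}. \tag{4}
$$
The last inequality is an equality for $k=2$. For $k=1$ it says that the $\ell^1$ norm dominates the $\ell^2$ norm.

**Rescaling.** Fix $x$ and $n\ge n_0$, and put $\rho=\rho_n(x)$. Then $\rho\le n^{-1/2}$, and $\rho\le d(T^jx)$ for $0\le j<n$. Thus moving $x$ by $h\in[0,\rho/2]$ multiplies each $d(T^jx)$ by a factor in $[\frac12,2]$. It follows that $\varphi_n$ is $C^2$ on $[x,x+\rho/2]$, and that $\rho/2\le\rho_n\le2\rho$ there. By (4), the function
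$$
g(t)=\varphi_n(x+t\rho/2)-\varphi_n(x),\qquad 0\le t\le1,
$$
satisfies
$$
g(0)=0,\qquad |g''|\le K,\qquad g^{(k)}\ge c/4^{k}.
$$

**Stopping.** If $k=1$, then $g(1)\ge c/4$. If $k=2$, then
$$
g(1)-2g(\tfrac12)+g(0)\ge\tfrac14\min g''\ge c/64.
$$
In both cases $\max|g|\ge c/192>a$. So there is $\tau\in(0,1]$ with $|g(\tau)|=a$.

By the mean value theorem, $|g'|=a/\tau$ at some point. Since $|g''|\le K$, we have $|g'|\le a/\tau+K\le(a+K)/\tau$ on all of $[0,1]$. Therefore
$$
\big|\,|g(t)|-a\,\big|\le|g(t)-g(\tau)|\le(a+K)(1-t/\tau)\qquad\text{for }0\le t\le\tau .
$$
This is (2), with $r=\tau\rho/2$ and $h=t\rho/2$. ∎

**Proof of Theorem 1.** A subgroup of $\mathbb R$ that contains an interval is $\mathbb R$. So it suffices to show that every $a\in(0,c/200)$ is an essential value.

Fix a set $C$ with $\mu(C)>0$ and a number $\varepsilon\in(0,a)$. Put $\theta=\varepsilon/(a+K)<1$, and let
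$$
D_N=\big\{x\in C:\ \mu([x,x+r]\setminus C)\le\theta r/3\ \text{ for all }0<r\le N^{-1/2}\big\}.
$$
This set is measurable, being the intersection of $C$ with a closed set. By Lebesgue's density theorem, the sets $D_N$ increase to almost all of $C$. Fix $N\ge n_0$ with $\mu(D_N)>0$.

Lemma 1 gives $x$ and $n\ge N$ with
$$
x\in D_N,\qquad T^nx\in D_N,\qquad|\varphi_n(x)|<\varepsilon .
$$
Take $r\le N^{-1/2}$ from Lemma 2, and let $H=[(1-\theta)r,\,r]$. By (2),
$$
\big|\,|\varphi_n(x+h)|-a\,\big|<2\varepsilon\qquad\text{for all }h\in H .
$$

The interval $H$ has length $\theta r$. The set of $h\in H$ with $x+h\notin C$ has measure at most $\theta r/3$. So does the set of $h\in H$ with $T^n(x+h)=T^nx+h\notin C$. The remaining $h$ give a set of points $z=x+h$, of positive measure, with
$$
z\in C,\qquad T^nz\in C,\qquad \big|\,|\varphi_n(z)|-a\,\big|<2\varepsilon .
$$
For each such $z$, either $\varphi_n(z)$ or $\varphi_{-n}(T^nz)=-\varphi_n(z)$ is within $2\varepsilon$ of $a$. So one of the times $n$ and $-n$ satisfies the condition in the definition of an essential value, with $2\varepsilon$ in place of $\varepsilon$. Since $C$ and $\varepsilon$ were arbitrary, $a$ is an essential value. ∎

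## 3. Further consequences of the same proof

**One-sided singularities.** The model function of [FaL] is $\varphi(x)=-1-\log(1-x)$ on $[0,1)$. It has $B=0$, so it lies outside the definition above. Our proof applies to it unchanged, for every irrational $\alpha$, with $d(x)=1-x$ and $k=2$. Indeed $\varphi''=d^{-2}$, so (1) holds, and the proof only moves a point $x$ to the right, by at most $d(x)/2$.

**Power singularities and interval exchanges.** Let $\Sigma\subset\mathbb T$ be finite and nonempty. Let $T$ be an ergodic automorphism of $(\mathbb T,\mu)$ that is a translation on each arc of $\mathbb T\setminus\Sigma$. This includes all irrational rotations and all interval exchanges that are ergodic for Lebesgue measure.

**Theorem 2.** *Let $0\le\gamma<1$, and let $\varphi\in C^2(\mathbb T\setminus\Sigma)$ have zero mean. Suppose that at each $s\in\Sigma$ the function $|x-s|^{2+\gamma}\varphi''(x)$ has a left limit $A_s$ and a right limit $B_s$, both in $\mathbb R\setminus\{0\}$. Suppose that the $A_s$ have a common sign, and that the $B_s$ have a common sign. Then $(x,y)\mapsto(Tx,\,y+\varphi(x))$ is ergodic.*

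*Proof.* Lemma 1 and Schmidt's criterion hold for any ergodic $T$. We repeat the rest of Section 2 with three changes.

*(i) The function $d$.* Let $\delta=\operatorname{dist}(\cdot,\Sigma)$, and now put $d=\frac12\delta^{1+\gamma/2}$. This function is $1$-Lipschitz, it satisfies $d\le\delta\le1$, and $\int d^{-k}\,d\mu=\infty$ for $k=1,2$.

By l'Hôpital's rule, the left and right limits of $\delta^{1+\gamma}\varphi'$ at $s$ are $A_s/(1+\gamma)$ and $-B_s/(1+\gamma)$. Since $\gamma<1$, $\varphi$ is integrable. Choose $k$ and the sign of $\varphi$ as before. By the sign hypothesis, one choice works for all $s$. Since $\delta^{-2-\gamma}=\frac14d^{-2}$ and $\delta^{-1-\gamma}\ge\frac12d^{-1}$, the inequalities (1) hold for suitable $c$ and $K$.

*(ii) Discontinuities of $T$.* If $0\le h\le\rho_n(x)/2$, then $h<\delta(T^jx)$ for $0\le j<n$. By induction, $T^j(x+h)=T^jx+h$ for $0\le j\le n$. So these iterates are translations on the interval we use.

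*(iii) Weyl's theorem.* Birkhoff's theorem, applied to truncations of $d^{-k}$, gives a measurable and almost everywhere finite function $n_0(x)$ such that
$$
c\sum_{j=0}^{n-1}d(T^jx)^{-k}\ge4Kn\qquad\text{for }n\ge n_0(x).
$$
On $[x,x+\rho_n(x)/2]$, each term is at least a quarter of its value at $x$. Hence (3) and (4) hold on this interval, which is the only place where they are used. So Lemma 2 holds for $n\ge n_0(x)$. Add the condition $n_0(x)\le N$ to the definition of $D_N$. These sets still increase to almost all of $C$, and the rest of the proof is unchanged. ∎

For a rotation with a single singularity, the sign hypothesis is automatic. Theorem 2 thus gives ergodicity for power singularities $|x|^{-\gamma}$, $0<\gamma<1$, over every irrational rotation. Fayad and Lemańczyk noted that no such $\alpha$ was known [FaL, §1.2], and Dolgopyat and Fayad [DF] also asked for examples.

With $\gamma=0$, Theorem 2 answers the problem on interval exchanges in [FaL, §1.4] under the sign hypothesis. That hypothesis cannot simply be dropped from Theorem 2. Over a rotation, take $u(x)=\log|\sin\pi x|$ and $\varphi=u\circ T-u$. Then $\varphi$ has two logarithmic singularities, and $y-u(x)$ is a nonconstant invariant function.

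## References

[Aa] J. Aaronson, *An Introduction to Infinite Ergodic Theory*, Math. Surveys Monogr. 50, AMS, 1997.

[ABT] F. Argentieri, P. Berk, F. Trujillo, *Ergodicity of skew products over typical IETs*, arXiv:2405.07645.

[At] G. Atkinson, *Recurrence of co-cycles and random walks*, J. London Math. Soc. (2) 13 (1976), 486–488.

[BFT] P. Berk, K. Frączek, F. Trujillo, *On the ergodicity of anti-symmetric skew products with singularities and its applications*, arXiv:2412.21067.

[BTU] P. Berk, F. Trujillo, C. Ulcigrai, *Ergodicity of explicit logarithmic cocycles over IETs*, Math. Ann. (2025); arXiv:2210.16343.

[CC] N. Chevallier, J.-P. Conze, *Ergodicity of cocycles over 2-dimensional rotations*, arXiv:2501.15905.

[CR] J. Chaika, D. Robertson, *Ergodicity of skew products over linearly recurrent IETs*, arXiv:1709.01575.

[DF] D. Dolgopyat, B. Fayad, *Limit theorems for toral translations*, arXiv:2006.11748.

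[FaL] B. Fayad, M. Lemańczyk, *On the ergodicity of cylindrical transformations given by the logarithm*, Mosc. Math. J. 6 (2006), 657–672; arXiv:math/0509626.

[FrL] K. Frączek, M. Lemańczyk, *On symmetric logarithm and some old examples in smooth ergodic theory*, Fund. Math. 180 (2003), 241–255.

[FU] K. Frączek, C. Ulcigrai, *On the asymptotic growth of Birkhoff integrals for locally Hamiltonian flows and ergodicity of their extensions*, Comment. Math. Helv. 99 (2024), 231–354.

[Ra] M. Ratner, *Horocycle flows, joinings and rigidity of products*, Ann. of Math. 118 (1983), 277–313.

[Sch] K. Schmidt, *Cocycles on Ergodic Transformation Groups*, Macmillan Lectures in Mathematics 1, Macmillan India, 1977.
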